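\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumitem}
\usepackage[margin=1.3in]{geometry}
\setlist{nosep}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Kc}{K^{\mathrm{cont}}}
\newcommand{\kc}{k^{\mathrm{cont}}}
\newcommand{\Kn}{K_{\geq 0}}
\newcommand{\lis}{\mathrm{lis}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\an}{a_{\mathrm{an}}}
\newcommand{\Prof}{\mathrm{Prof}}
\newcommand{\Spt}{\mathrm{Spt}}
\newcommand{\bQ}{\overline{\QQ(n)}}
\DeclareMathOperator{\Fil}{Fil}
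\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}
\title{A motivic cohomology for adic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct motivic cohomology for non-archimedean analytic spaces. On every finite dimensional qcqs analytic adic space it is the second page of a multiplicative spectral sequence converging to continuous $K$-theory, that is, to the $K$-theory of nuclear modules. We prove the Beilinson--Lichtenbaum formula and, for rigid spaces in characteristic zero, the projective bundle formula.

As an application, over $\QQ_p$ we describe the rational theory in terms of de Rham cohomology and valued residue fields, and compute it for smooth curves over $p$-adic fields in all weights at least three.
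\end{abstract}

\tableofcontents

\section{Introduction}

Beilinson predicted that the $K$-theory of a scheme is assembled from motivic cohomology, as topological $K$-theory is from singular cohomology, \cite{Bei87}. For smooth varieties this is a theorem of Friedlander, Suslin and Levine, \cite{FS02}, \cite{Lev08}. For singular schemes it was settled recently by Elmanto and Morrow, \cite{EM23}, by Kelly and Saito, \cite{KS24}, and in mixed characteristic by Bouis, \cite{Bou24}. The construction of Kelly and Saito has two steps. Left Kan extension from smooth algebras produces connective $K$-theory, and procdh sheafification restores the negative $K$-groups.

Procdh descent also gives rigid analytic spaces a $K$-theory, \cite{Mor16}, \cite{KST19}. For a complete Tate ring $A$ with ring of definition $A_0$ and pseudo-uniformiser $\pi$, \emph{continuous $K$-theory} is the pushout of spectra
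\begin{equation} \label{equa:Kcont}
\Kc(A) = K(A) \sqcup_{K(A_0)} \lim_j K(A_0/\pi^j).
\end{equation}
By work of Efimov and Andreychev it is the $K$-theory of the nuclear modules of Clausen and Scholze, \cite{Efi25}, \cite{And23}.

The corresponding motivic cohomology has been missing. The motives of Ayoub and Scholze, \cite{Ayo15}, \cite{Sch24}, contract the unit disc and so kill the units close to $1$, all of which survive in $\Kc_1$. The continuous motivic complexes of Bloch, Esnault and Kerz, \cite{BEK14}, live on smooth formal schemes over Witt vectors, in weights less than $p$. Continuous $K$-theory of smooth rigid spaces has lately been represented in an analytic $\mathbb{A}^1$-homotopy category, \cite{DYZ26}, \cite{Inv26}, but we know of no construction of a motivic filtration on it.

We obtain one by inserting a completion between Kan extension and sheafification. Write $C(T,A)$ for the continuous maps $T \to A$.

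\begin{defi}[Definition~\ref{defi:Zn}]
Let $\ZZ(n)^{\lis}$ be the left Kan extension of motivic cohomology from smooth $\ZZ$-algebras. The \emph{motivic complex} $\ZZ(n)$ of an analytic adic space is the sheafification of the coend
\[ U \mapsto \int^{T} \ZZ(n)^{\lis}\bigl(C(T, \OO(U))\bigr) \otimes \Sph[[T]], \]
where $T = \lim T_i$ runs over metrisable profinite sets and $\Sph[[T]] = \lim \Sigma^\infty_+ T_i$.
\end{defi}

Informally, we allow continuous families of algebraic classes to be integrated against measures. Our main result is the analytic form of Beilinson's prediction. It needs no smoothness, Noetherian or reduction hypothesis, so it applies to singular rigid spaces and to perfectoid spaces.

\begin{theo}[Theorem~\ref{theo:AH}]
Let $X$ be a qcqs analytic adic space of finite Krull dimension. There is a functorial, complete, multiplicative $\NN$-indexed filtration on $\Kc(X)$ with graded pieces $\ZZ(n)(X)[2n]$. It gives a convergent spectral sequence
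\[ E_2^{i,j} = H^{i-j}(X, \ZZ(-j)) \Rightarrow \Kc_{-i-j}(X), \]
and a decomposition $\Kc_i(X)_\QQ \cong \bigoplus_n H^{2n-i}(X, \QQ(n))$.
\end{theo}

On singular schemes, motivic cohomology differs from the classical formulas by cdh correction terms. On singular adic spaces no such terms appear.

\begin{theo}[Theorem~\ref{theo:properties}, Theorem~\ref{theo:PBF}]
We have $\ZZ(0) = \ZZ$ and $\ZZ(1) = \OO^\times[-1]$. The complex $\ZZ(n)$ lies in degrees $\leq n$, and over a field its top cohomology sheaf is completed Milnor $K$-theory. For $m$ invertible on $X$,
\[ \ZZ(n)/m \simeq \tau^{\leq n} R\varepsilon_* \mu_m^{\otimes n}, \]
where $\varepsilon$ is the projection from the \'etale site. For rigid spaces in characteristic zero the projective bundle formula holds.
\end{theo}

Over $\QQ_p$ the rational theory resembles Deligne cohomology.

\begin{theo}[Theorem~\ref{theo:exp}, Corollary~\ref{coro:curves}]
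If $X$ lies over $\QQ_p$ there is a fibre sequence of sheaves
\[ L\Omega^{<n}_X[-1] \to \QQ(n) \to \bQ, \]
where $L\Omega^{<n}_X$ is the truncated continuous derived de Rham complex and the stalks of $\bQ$ depend only on the completed valued residue fields. If $X$ is a smooth curve over a finite extension of $\QQ_p$ and $n \geq 3$, then
\[ H^i(X, \QQ(n)) \cong H^{i-1}_{\mathrm{dR}}(X). \]
\end{theo}

In characteristic $p$ one finds period rings instead. For $n \geq 2$ the group $H^1(\mathbb{C}_p^\flat, \QQ(n))$ is $(B^+_{\mathrm{crys}})^{\varphi = p^n}$, the space of sections of $\OO(n)$ on the Fargues--Fontaine curve, Prop.\ref{prop:FF}.

Several ideas come from elsewhere. Our completion is an elementary form of the solidification of Clausen and Scholze, \cite{CS19}, which Aoki applied to the $K$-theory of real algebras, \cite{Aok24}. That it computes continuous $K$-theory of a ring of definition, Prop.\ref{prop:congruence}, is a tool for which we claim no novelty. We prove it for want of a reference, using congruence subgroups and homology stability in the spirit of \cite{Sus84}. The passage from the local rings of an adic space to valuation rings follows \cite{Dah19}. The $p$-adic Hodge theory in Section~\ref{sec:dR} is that of \cite{AMMN} and \cite{BMS19}.

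\subsection{Future work}
We do not prove that Eq.\eqref{equa:Kcont} holds weight by weight with the procdh motivic cohomology of a formal model, and we do not prove the projective bundle formula in characteristic $p$. In dimension at least two, Corollary~\ref{coro:curves} is conditional on a case of the Beilinson--Parshin conjecture. All other results are unconditional.

\subsection{Notation and conventions}
Rings are commutative and Tate rings are complete. We write $K$ for nonconnective $K$-theory, and $\Kn$, $K_{<0}$ for its truncations. For a functor $E$ from rings to spectra, $E(R,I)$ is the fibre of $E(R) \to E(R/I)$, and $E$ is \emph{finitary} if it preserves filtered colimits. Connectivity is homological, and degrees of complexes are cohomological.

Throughout, $X$ is a qcqs analytic adic space whose underlying space has Krull dimension $d < \infty$.

\section{Definition of a completion}

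In this section we define the completion of a functor on rings, and prove the vanishing statement used to compute it, Prop.\ref{prop:measures}.

Let $\Prof$ be the category of metrisable profinite sets. It is essentially small. For $T = \lim T_i$ with $T_i$ finite put $\Sph[[T]] = \lim \Sigma^\infty_+ T_i$. This is a lax symmetric monoidal functor of $T$, and
\[ \pi_q \Sph[[T]] = \hom(C(T,\ZZ), \pi_q \Sph) \]
is the group of $\pi_q\Sph$-valued measures on $T$.

\begin{defi}
Let $\int: \mathrm{PSh}(\Prof, \Spt) \to \Spt$ be the colimit preserving functor which sends $\Sigma^\infty_+ C(-,T)$ to $\Sph[[T]]$. For a functor $E$ from rings to spectra and a topological ring $A$, put
\[ \widehat{E}(A) = \int E(C(-,A)). \]
\end{defi}

By Day convolution $\int$ is lax symmetric monoidal for the objectwise tensor product. It sends a constant presheaf to its value, so there is a natural map $F(\ast) \to \int F$. We call $F$ \emph{complete} if this map is an equivalence.

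The \emph{stalk} of $F$ at a point $t \in T$ is $F_t = \colim F(W)$, the colimit over clopen neighbourhoods $W$ of $t$. We call $F$ \emph{discrete} if $F(\ast) \to F_t$ is an equivalence for all $(T,t)$.

\begin{lemm} \label{lemm:stalks}
If all stalks of $F$ are $m$-connective then so is $\int F$. In particular, $\int$ inverts stalkwise equivalences, and discrete presheaves are complete.
\end{lemm}

\begin{proof}
Connective presheaves are generated under colimits by representables, so $\int$ preserves connectivity. Since $\Sph[[-]]$ sends finite disjoint unions to sums, $\int$ factors through sheafification $F \mapsto F'$ for finite clopen partitions. The presheaf $\pi_q F'$ is the sheafification of $\pi_q F$, and by compactness it vanishes if its stalks do.
\end{proof}

\begin{defi}
A tower $F = (\dots \to F_2 \to F_1)$ of presheaves of spectra on $\Prof$ is \emph{null} if it is uniformly bounded below and $\lim_j \int F_j = 0$.
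\end{defi}

Null towers are stable under shifts, cofibres and retracts.

\begin{lemm} \label{lemm:null}
A uniformly bounded below tower $F$ is null in each of the following cases.
\begin{enumerate}
\item For every $m$ there is a map between $F$ and a null tower whose cofibre is $m$-connective.
\item $F$ is the realisation of a simplicial object in connective null towers, or the homotopy orbits of a connective null tower under a group whose classifying space has finite skeleta.
\item For every $q$ the tower of presheaves $\pi_q F_j$ is pro-zero.
\item $F$ is connective and $\Sigma^\infty \Omega^\infty (F^{\oplus r})$ is null for every $r$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The functor $\lim_j \int$ lowers connectivity by at most one.

(2) Apply (1) to the skeleta.

(3) Each $\pi_q F$ is null, hence so is each $\tau_{\leq m} F$. Apply (1).

(4) Choose a degreewise finite simplicial model of $S^m$. It presents $\Omega^\infty \Sigma^m F$ as the realisation of a simplicial object with terms $\Omega^\infty(F^{\oplus r})$, so $\Sigma^{-m}\Sigma^\infty \Omega^\infty \Sigma^m F$ is null by (2). Its map to $F$ has $m$-connective fibre by Freudenthal's theorem. Apply (1).
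\end{proof}

\begin{prop} \label{prop:measures}
Let $Y$ be an ultrametric space with base point $y$, and let $Y_1 \supseteq Y_2 \supseteq \dots$ be a basis of neighbourhoods of $y$. Then the tower $\Sigma^\infty C(-,Y_j)$ is null.
\end{prop}

\begin{proof}
The presheaf $C(-,Y_j)$ is the filtered union of the presheaves represented by the compact subsets of $Y_j$. So $M_j = \pi_q \int \Sigma^\infty C(-,Y_j)$ is the group of compactly supported $\pi_q\Sph$-valued measures on $Y_j$ of total mass zero. Locally constant functions extend from a compact subset to $Y$, so we can regard the $M_j$ as a decreasing chain of groups of functionals on $C(Y,\ZZ)$.

Any $f \in C(Y,\ZZ)$ is constant on $Y_j$ for $j \gg 0$, and is then killed by $M_j$. Hence $\lim_j M_j = 0$. For the same reason, given $\mu_j \in M_j$ for all $j$, the sums $\nu_j = \sum_{i \geq j} \mu_i$ are well defined functionals. The set $\{y\} \cup \bigcup_{i \geq j} \mathrm{supp}(\mu_i)$ is compact, so $\nu_j \in M_j$. Since $\nu_j - \nu_{j+1} = \mu_j$, we get $\lim^1_j M_j = 0$.
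\end{proof}

\begin{coro} \label{coro:complete} \
\begin{enumerate}
\item Let $M$ be a topological abelian group which is complete and separated for a descending sequence of open subgroups $M_j$ defining its topology. Then $C(-,M)$ is complete.
\item Let $(F_j)$ be a tower of connective presheaves with $\pi_q F_j = C(-, \pi_q F_j(\ast))$, the groups $\pi_qF_j(\ast)$ being discrete. Then $F = \lim F_j$ is complete and $\int F \simeq \lim \int F_j$.
\end{enumerate}
\end{coro}

\begin{proof}
(1) The tower $C(-,M_j)$ is null by Prop.\ref{prop:measures} and Lem.\ref{lemm:null}(4). The quotient $C(-,M)/C(-,M_j)$ is discrete. So $\int C(-,M) = \lim M/M_j = M$.

(2) The homotopy presheaves of $P = \prod F_j$ are complete by (1). Hence so are the $\tau_{\leq m}P$, and by connectivity so is $P$. Now $F$ is the fibre of an endomorphism of $P$. Finally, each $F_j$ is discrete, and $F(\ast) \to \int F \to \lim \int F_j = F(\ast)$ is the identity.
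\end{proof}

\section{Local rings}

In this section we show that the sheafification of $\widehat{E}$ on $X$ only sees the values of $E$ on henselian local rings.

The space $X$ is spectral of dimension $d$, so it and its quasi-compact opens have homotopy dimension $\leq d$, \cite[Thm.3.12]{CM21}. Thus equivalences of sheaves of spectra are detected on stalks, and a sheaf with $m$-connective stalks has $(m-d)$-connective global sections. Global sections also commute with colimits. The Tate affinoid opens $U$ form a basis of $X$. For a functor $G$ on Tate rings we write $\an G$ for the sheaf associated to $U \mapsto G(\OO(U))$.

For $x \in X$ let $k(x)^+ \subseteq k(x)$ be the valuation ring of the residue field. For $t \in T \in \Prof$ put
\[ \OO_{x,t} = \colim_{U \ni x,\, W \ni t} C(W, \OO(U)). \]
When $T$ is a point this is the local ring $\OO_x$.

\begin{prop} \label{prop:local}
The ring $\OO_{x,t}$ is henselian local with residue field $k(x)$.
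\end{prop}

\begin{proof}
Choose a pseudo-uniformiser $\pi$ near $x$, and define $\OO^+_{x,t}$ in the same way using $\OO^+$. It is a filtered colimit of $\pi$-adically complete rings $C(W,A_0)$, where $A_0 \subseteq \OO^+(U)$ is a ring of definition. So the ideal $\pi\OO^+_{x,t}$ is henselian.

Let $\mathfrak{n}$ be the kernel of the surjection $\OO_{x,t} \to k(x)$ and let $f \in \mathfrak{n}$. For $U$ small we have $f(t)/\pi \in \OO^+(U)$. As $\OO^+(U)$ is open, $f/\pi$ takes values in $\OO^+(U)$ near $t$. Hence $\mathfrak{n} \subseteq \pi\OO^+_{x,t}$. A subideal of a henselian ideal is henselian, and being henselian depends only on the underlying nonunital ring. So $(\OO_{x,t}, \mathfrak{n})$ is a henselian pair whose quotient is a field.
\end{proof}

\begin{coro} \label{coro:local}
Suppose $X$ lies over a ring $\Lambda$, and let $E$ be a finitary functor on $\Lambda$-algebras. Let $(R,\mathfrak{m})$ run over the henselian local $\Lambda$-algebras with infinite residue field.
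\begin{enumerate}
\item If each $E(R)$ is $m$-connective, then so are the stalks of $\an \widehat{E}$. In particular, $E \mapsto \an\widehat{E}$ inverts maps which are equivalences on all such $R$.
\item If each $E(R) \to E(R/\mathfrak{m})$ is an equivalence, then $\an E \simeq \an \widehat{E}$.
\end{enumerate}
\end{coro}

\begin{proof}
The stalk of $\an\widehat{E}$ at $x$ is $\int F$ for $F = \colim_{U \ni x} E(C(-,\OO(U)))$, and $F_t = E(\OO_{x,t})$. The field $k(x)$ is infinite since its valuation is nontrivial. Apply Prop.\ref{prop:local} and Lem.\ref{lemm:stalks}, noting that $F$ is discrete in case (2).
\end{proof}

\section{Continuous $K$-theory}

In this section we recover $\Kc$ from connective algebraic $K$-theory, Thm.\ref{theo:K}. This plays the role that $a_{\mathrm{procdh}}\Kn \simeq K$ plays in \cite{KS24}.

For a nonzero divisor $\pi$ in a ring $R$, put
\[ Q(R) = \cofib\bigl(K(R) \to K(R[\tfrac1\pi])\bigr), \qquad q(R) = \cofib\bigl(\Kn(R) \to \Kn(R[\tfrac1\pi])\bigr). \]
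The map $\pi_i q(R) \to \pi_i Q(R)$ is bijective for $i \geq 1$ and injective for $i = 0$. We use the following known results.

\begin{enumerate}
\item[(K1)] If $R \to R'$ is a map of $\pi$-torsion free rings which is an isomorphism modulo $\pi$, then $Q(R) \simeq Q(R')$, \cite{Wei80}, \cite{Tam18}.
\item[(K2)] If $B \to R$ maps an ideal $J$ isomorphically onto an ideal generated by a nonzero divisor, then $\{K_i(B,J^j)\}_j \to \{K_i(R,J^j)\}_j$ is an isomorphism of pro-groups, \cite{GH06}, \cite{GH11}, \cite{Mor18}.
\item[(K3)] The spectrum \eqref{equa:Kcont} is independent of $A_0$, \cite[Prop.5.4]{KST19}. It is the $K$-theory of nuclear modules, hence functorially an $E_\infty$-algebra over $K(A)$, and it defines a sheaf on analytic adic spaces, \cite{Efi25}, \cite{And23}; cf.\ also \cite[Thm.4.15]{DYZ26}.
\item[(K4)] Negative $K$-groups are nil-invariant, and vanish on valuation rings, \cite[Thm.1.3]{KM21}.
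\end{enumerate}

Apply (K2) to the unitalisations $B = \ZZ \oplus \pi^l R$ for all $l$. In the resulting system indexed by $j \geq l$ the diagonal is cofinal, so
\begin{equation} \label{equa:proexc}
\{K_i(\ZZ \oplus \pi^j R, \pi^j R)\}_j \cong \{K_i(R, \pi^j R)\}_j.
\end{equation}

\begin{prop} \label{prop:congruence}
Let $A_0$ be $\pi$-adically complete and $\pi$-torsion free. Then the tower $\Kn(C(-,A_0), \pi^j)$ is null.
\end{prop}

\begin{proof}
Write $R = C(-,A_0)$ and $J_j = \pi^j R = C(-,\pi^j A_0)$. The values of $R$ are $\pi$-adically complete and $\pi$-torsion free. So $R \to R/J_j$ is bijective on $K_0$ and surjective on $K_1$, and our tower is $\tau_{\geq 1}K(R,J_j)$.

\emph{Step 1.} Put $F_j = \tau_{\geq 1} K(\ZZ \oplus J_j, J_j)$. By Eq.\eqref{equa:proexc}, the kernel and cokernel of $\pi_i F_j \to \pi_i \tau_{\geq 1}K(R,J_j)$ are pro-zero when evaluated on the Cantor set. Every nonempty $T \in \Prof$ is a retract of the Cantor set, so they are pro-zero as presheaves. By Lem.\ref{lemm:null}(3) it suffices to show that $F$ is null.

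\emph{Step 2.} Fix $r \geq 1$. For $n \leq \infty$ let
\[ D_{n,j} = \cofib\bigl(\Sigma^\infty_+ BGL_n(\ZZ)^r \to \Sigma^\infty_+ BGL_n(\ZZ \oplus J_j)^r\bigr). \]
Suppose $n$ is finite. The ideal $J_j$ lies in the Jacobson radical, so $GL_n(\ZZ \oplus J_j) = G_j \rtimes GL_n(\ZZ)$ with $G_j = 1 + M_n(J_j)$. As a presheaf of pointed sets, $G_j$ is $C(-,(\pi^jA_0)^{n^2})$. Hence all terms of the bar construction for $\Sigma^\infty BG_j^r$ are null, Prop.\ref{prop:measures}. We have
\[ D_{n,j} = (\Sigma^\infty BG_j^r)_{hGL_n(\ZZ)^r}, \]
and $BGL_n(\ZZ)$ has a model with finite skeleta, \cite{BS73}. So $D_n$ is null by two applications of Lem.\ref{lemm:null}(2).

\emph{Step 3.} All values of $\ZZ \oplus J_j$ have the same stable rank as $\ZZ$. By homology stability, \cite{vdK80}, the connectivity of $D_{n,j} \to D_{\infty,j}$ tends to infinity with $n$, uniformly in $j$ and $T$. So $D_\infty$ is null, Lem.\ref{lemm:null}(1).

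Since $\Sigma^\infty_+ BGL = \Sigma^\infty_+\Omega^\infty \tau_{\geq 1}K$ and $\tau_{\geq 1} K(\ZZ \oplus J_j) = \tau_{\geq 1} K(\ZZ) \oplus F_j$, we have
\[ D_{\infty,j} = \Sigma^\infty_+ BGL(\ZZ)^r \otimes \Sigma^\infty \Omega^\infty (F_j^{\oplus r}). \]
The second factor is a retract of this, and so is null. As $r$ was arbitrary, Lem.\ref{lemm:null}(4) shows that $F$ is null.
\end{proof}

\begin{theo} \label{theo:K}
For every Tate ring $A$ the map $\Kc(A) \to \widehat{\Kc}(A)$ is an equivalence. The resulting map $\widehat{\Kn} \to \Kc$ induces an equivalence of sheaves of $E_\infty$-rings on $X$,
\[ \an \widehat{\Kn} \simeq \Kc. \]
\end{theo}

\begin{proof}
Fix $\pi \in A_0 \subseteq A$ and put $R = C(-,A_0)$. Then $R(T)$ is a ring of definition of $C(T,A)$, and $R/\pi^j = C(-,A_0/\pi^j)$. Let $\kc$ be the pushout \eqref{equa:Kcont} formed with $\Kn$ in place of $K$. It is a functor of the pair $(A,A_0)$.

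\emph{Step 1.} We claim that $Q(R)$ and $q(R)$ are discrete. The maps $A_0 \to R_t \to A_0$ compose to the identity and are isomorphisms modulo $\pi$. So they induce equivalences on $Q$, by (K1). The map $q(R_t) \to q(A_0)$ is split surjective on homotopy groups, and it is injective on them because $\pi_* q \subseteq \pi_* Q$.

\emph{Step 2.} The presheaf $K(R/\pi)$ is discrete, and Cor.\ref{coro:complete}(2) applies to the connective tower $K(R/\pi^j,\pi)$. So $\lim_j K(R/\pi^j)$ is complete. The cofibre of its map to $\Kc(C(-,A))$ is $Q(R)$, which is complete by Step 1. This proves the first assertion. The same argument gives $\kc \simeq \widehat{\kc}$.

\emph{Step 3.} Consider
\[ \int \Kn(R) \to \int \lim_j \Kn(R/\pi^j) \to \lim_j \int \Kn(R/\pi^j). \]
The second map is an equivalence by Cor.\ref{coro:complete}(2), and the composite is one by Prop.\ref{prop:congruence}. So the first is too. Taking a pushout, $\widehat{\Kn}(A) \simeq \widehat{\kc}(A)$. Thus, naturally in $(A,A_0)$, the map $\widehat{\Kn}(A) \to \Kc(A)$ is the canonical map $\kc(A) \to \Kc(A)$. By nil-invariance its cofibre is
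\[ K_{<0}(A) \sqcup_{K_{<0}(A_0)} K_{<0}(A_0/\pi). \]

\emph{Step 4.} Take the colimit over $U \ni x$ and $A_0 \subseteq \OO^+(U)$. The stalk of the cofibre at $x$ is
\[ K_{<0}(\OO_x) \sqcup_{K_{<0}(\OO_x^+)} K_{<0}(\OO_x^+/\pi). \]
The kernel of $\OO_x^+ \to k(x)^+$ is $\pi$-divisible, so $\OO_x^+/\pi = k(x)^+/\pi$. The reduction of this ring is a valuation ring, so the last term vanishes by (K4). By (K1) we have $Q(\OO_x^+) = Q(k(x)^+)$, and this is $1$-connective by (K4). So $K_{<0}(\OO_x^+) \simeq K_{<0}(\OO_x)$, and the stalk is zero.

The maps $\widehat{\Kn} \to \widehat{\Kc} \leftarrow \Kc$ are multiplicative because $\int$ is lax symmetric monoidal.
\end{proof}

\section{Analytic motivic complex}

In this section we construct the motivic filtration and describe its graded pieces.

Let $\Fil^\bullet \Kn$ be the left Kan extension to all rings of the slice filtration on the $K$-theory of smooth $\ZZ$-algebras. It is a finitary functor to $\NN$-filtered $E_\infty$-rings, and its graded pieces are written $\ZZ(n)^{\lis}[2n]$, with $\ZZ(n)^{\lis}$ taking values in $D(\ZZ)$. Its zeroth term is $\Kn$ by a theorem of Bhatt and Lurie, \cite[Ex.A.0.6]{EHKSY}. Write $\ZZ_p(n)^{\syn}$ for the syntomic cohomology of \cite{BL22}. This is \'etale cohomology if $p$ is invertible, and on $p$-henselian rings it depends only on the derived $p$-completion.

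We use the following known properties; \cite{BEM25} and \cite{Bou24} are general references. In (L2)--(L4), $R$ is a henselian local ring.

\begin{enumerate}
\item[(L1)] The filtration splits naturally and multiplicatively over $\QQ$. For each prime $\ell$ there is a natural endomorphism $\psi^\ell$ of $\Fil^\bullet\Kn[\frac1\ell]$ acting on $\gr^n$ by $\ell^n$, \cite{Rio10}.
\item[(L2)] $\Fil^n\Kn(R)$ is $n$-connective, $\ZZ(0)^{\lis}(R) = \ZZ$, and $\ZZ(1)^{\lis}(R) = R^\times[-1]$, cf.\cite{Gei04}.
\item[(L3)] A natural multiplicative map $\ZZ(n)^{\lis} \to \ZZ_p(n)^{\syn}$ identifies $\ZZ(n)^{\lis}(R)/p^r$ with $\tau^{\leq n}(\ZZ_p(n)^{\syn}(R)/p^r)$, \cite{Gei04}, \cite{BM23}, \cite{BEM25}. The complementary truncation $\tau^{>n}$ depends only on the residue field, \cite[Thm.5.2]{AMMN}.
\item[(L4)] If $R$ contains a field and has infinite residue field, the symbol map $K^M_n(R) \to H^n(\ZZ(n)^{\lis}(R))$ is bijective, \cite{Ker09}, \cite[\S 7]{EM23}.
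\end{enumerate}

\begin{defi} \label{defi:Zn}
For $n \geq 0$ we define sheaves on $X$ by
\[ \ZZ(n) = \an \widehat{\ZZ(n)^{\lis}}, \qquad \Fil^n \Kc = \an \widehat{\Fil^n \Kn}. \]
We put $\QQ(n) = \ZZ(n) \otimes \QQ$, and $\ZZ(n) = 0$ for $n < 0$.
\end{defi}

\subsection{The spectral sequence}

\begin{theo} \label{theo:AH}
The spectra $\Fil^n \Kc(X)$ form a multiplicative $\NN$-indexed filtration of $\Kc(X)$, functorial in $X$, with
\[ \gr^n \Kc(X) \simeq \ZZ(n)(X)[2n]. \]
The term $\Fil^n \Kc(X)$ is $(n-d)$-connective, so the filtration is complete and its spectral sequence converges strongly. The filtration splits naturally and multiplicatively over $\QQ$.
\end{theo}

\begin{proof}
The functor $E \mapsto (\an\widehat{E})(X)$ is lax symmetric monoidal and preserves colimits. This gives the products, the graded pieces and, with (L1), the splitting. The zeroth term is $\Kc(X)$ by Thm.\ref{theo:K}. The stalks of $\Fil^n\Kc$ are $n$-connective by (L2) and Cor.\ref{coro:local}(1), which gives the connectivity bound.
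\end{proof}

We write $R\varepsilon_*\mu_m^{\otimes n}$ for $\an R\Gamma_{\text{\'et}}(\Spec(-), \mu_m^{\otimes n})$. On a rigid space this is the direct image from the \'etale site, \cite[\S 3.2]{Hub96}.

\begin{theo} \label{theo:properties} \
\begin{enumerate}
\item $\ZZ(0) = \ZZ$ and $\ZZ(1) = \OO^\times[-1]$.
\item $\ZZ(n)$ lies in degrees $\leq n$, so $H^i(X,\ZZ(n)) = 0$ for $i > n+d$.
\item If $X$ lies over a field then $\mathcal{H}^n(\ZZ(n))$ is the sheaf of abelian groups associated to $\pi_0\widehat{K^M_n}$.
\item If $m$ is invertible on $X$ then $\ZZ(n)/m \simeq \tau^{\leq n}R\varepsilon_*\mu_m^{\otimes n}$.
\item If $X$ is a smooth rigid space over a field $L$ of characteristic $p$ with $[L:L^p] < \infty$, then $\ZZ(n)/p^r \simeq \an W_r\Omega^n_{\log}[-n]$.
\end{enumerate}
\end{theo}

\begin{proof}
(1) By (L2) and Cor.\ref{coro:local} we have $\ZZ(0) = \ZZ$ and $\ZZ(1) = \an\widehat{\mathbb{G}_m}[-1]$. The group $A^\times$ is complete for the subgroups $1 + \pi^jA_0$, so $\widehat{\mathbb{G}_m}(A) = A^\times$ by Cor.\ref{coro:complete}(1).

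(2) This was shown in the proof of Thm.\ref{theo:AH}.

(3) Apply Cor.\ref{coro:local}(1), with (L2) and (L4), to the fibres of
\[ \ZZ(n)^{\lis} \leftarrow \tau^{\leq n}\ZZ(n)^{\lis} \to H^n(\ZZ(n)^{\lis})[-n] \leftarrow K_n^M[-n]. \]

(4) The \'etale cohomology of a henselian local ring is that of its residue field. So $\ZZ(n)/m = \an\ZZ(n)^{\lis}/m$ by (L3) and Cor.\ref{coro:local}(2). The formula can now be checked on the henselian local rings $\OO_x$, where it is (L3).

(5) Let $A = \OO(U)$, with $U$ so small that Frobenius makes $A$ a finite free module over itself. If $e_1,\dots,e_N$ is a basis, then $(a_i) \mapsto \sum a_i^p e_i$ is a homeomorphism $A^N \to A$ by the open mapping theorem. So the derived relative Frobenius of $A \to C(T,A)$ is an isomorphism, and hence $L_{C(T,A)/A} = 0$. It follows that $\wedge^i L_{C(T,A)/\FF_p} = C(T,\Omega^i_A)$, where $\Omega^i_A$ is finite projective. This presheaf is complete by Cor.\ref{coro:complete}(1).

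On $\FF_p$-algebras, $\ZZ_p(n)^{\syn}/p$ has a natural finite filtration by shifts of the $\wedge^i L_{-/\FF_p}$, \cite[Lem.4.16]{EM23}. So completion does not change its value on $A$. By (L3) and Cor.\ref{coro:local}(2), completion does not change the sheafified cofibre of $\ZZ(n)^{\lis}/p \to \ZZ_p(n)^{\syn}/p$ either. Hence $\ZZ(n)/p^r = \an\ZZ(n)^{\lis}/p^r$. Finally, $\OO_x$ is ind-smooth over $\FF_p$ by Popescu's theorem, and on such rings the truncation in (L3) is $W_r\Omega^n_{\log}[-n]$, \cite[\S 8]{BMS19}.
\end{proof}

In particular $\Kc_i(X) = 0$ for $i < -d$ and $\Kc_{-d}(X) = H^d(X,\ZZ)$. So Theorem~\ref{theo:properties}(2) refines the analytic Weibel vanishing of \cite{Dah19} to all weights.

\subsection{Projective bundles}

\begin{theo} \label{theo:PBF}
Let $X$ be a qcqs rigid space over a field of characteristic zero, and $P \to X$ the projectivisation of a vector bundle of rank $r+1$. Let $h \in H^2(P,\ZZ(1))$ be the class of $\OO(1)$. Then the powers of $h$ induce an equivalence
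\[ \bigoplus_{i=0}^r \ZZ(n-i)(X)[-2i] \simeq \ZZ(n)(P). \]
\end{theo}

\begin{proof}
We can assume that $X$ is affinoid with ring $A$ and that $P = \PP^r_X$. It suffices to argue rationally and modulo each prime $\ell$. Note that a map of locally ringed spaces from an adic space to a smooth $\ZZ$-scheme induces a pullback on filtered $K$-theory, by Zariski descent.

\emph{Step 1.} Applying (K1) and (K3) to the standard covering gives a cofibre sequence of $K(\PP^r_\ZZ)$-modules
\[ K(\PP^r_{A_0} \textrm{ on } \pi) \to \lim_j K(\PP^r_{A_0/\pi^j}) \to \Kc(P). \]
So the algebraic projective bundle formula gives
\begin{equation} \label{equa:PBFK}
\Kc_*(X) \otimes K_0(\PP^r_\ZZ) \cong \Kc_*(P).
\end{equation}
Rationally this respects the weight decompositions, and $K_0(\PP^r_\ZZ)_\QQ = \QQ[h]/h^{r+1}$. This proves the rational case.

\emph{Step 2.} Put $\cF_n = \ZZ(n)/\ell$. The field $k(x)$ is henselian for its rank one valuation. So by Thm.\ref{theo:properties}(4) the stalk of $\cF_n$ at $x$ is the truncated Galois cohomology of the completion of $k(x)$. Thus $\cF_n$ is overconvergent, and its cohomology can be computed on the Berkovich space, which is compact Hausdorff, \cite[\S 8]{Hub96}. By proper base change in topology, the stalks of its direct image along any map of qcqs rigid spaces are the values of $\cF_n$ on the fibres.

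This has two consequences. First, the formula modulo $\ell$ can be checked on fibres, so we can take $X = \Spa(L)$ with $L$ a complete field. Second, $\cF_n$ sends blowup squares to cartesian squares.

\emph{Step 3.} Suppose $r = 1$, and let $C_n$ be the cofibre of
\[ \cF_n(L) \oplus \cF_{n-1}(L)[-2] \to \cF_n(\PP^1_L). \]
Both sides lie in degrees $\leq n+1$. Both map to $R\Gamma_{\text{\'et}}(\PP^1_L, \mu_\ell^{\otimes n})$, bijectively on cohomology in degrees $\leq n$ and injectively in degree $n+1$. So $C_n$ is concentrated in degree $n+1$.

The classes $1$ and $1 - [\OO(-1)]$ define a map
\[ \Fil^\bullet \Kc(L) \oplus \Fil^{\bullet-1}\Kc(L) \to \Fil^\bullet \Kc(\PP^1_L). \]
Its cofibre modulo $\ell$ has zeroth term zero by Eq.\eqref{equa:PBFK}. Its $n$th graded piece is $C_n[2n]$, which sits in homotopical degree $n-1$. Differentials raise $n$ and lower the homotopical degree, so they all vanish. Hence every $C_n$ is zero. By Step 2 the formula holds modulo $\ell$ for all $\PP^1$-bundles.

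\emph{Step 4.} We use induction on $r$. Let $B$ be the blowup of $\PP^r_L$ in a coordinate point. It is a $\PP^1$-bundle over $\PP^{r-1}_L$ with the exceptional divisor $E$ as a section. The class $h$ has degree one on the fibres and vanishes on $E$. By Steps 2 and 3, the reduced cohomology of $\PP^r_L$ is the cohomology of the pair $(B,E)$, which is $h$ times the cohomology of $\PP^{r-1}_L$. By induction it has basis $hg^i$ for $0 \leq i < r$, where $g$ is the hyperplane class of $\PP^{r-1}_L$. The identity $hg = h^2$ holds already in the algebraic Chow ring of $B$, so this basis is $h, \dots, h^r$.
\end{proof}

\section{Application to $p$-adic spaces} \label{sec:dR}

In this section we compute the rational theory in terms of $p$-adic Hodge theory.

\subsection{De Rham cohomology}

Suppose $X$ lies over $\Spa(\QQ_p,\ZZ_p)$, and take $\pi = p$. For a $p$-complete, $p$-torsion free ring $A_0$, the graded Beilinson fibre square gives a natural equivalence
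\begin{equation} \label{equa:AMMN}
\ZZ_p(n)^{\syn}(A_0,p)[\tfrac1p] \simeq (L\Omega^{<n}_{A_0/\ZZ})^\wedge_p[\tfrac1p][-1].
\end{equation}
In \cite[Thm.6.17]{AMMN} this comes from a natural isogeny on quasisyntomic rings, and it extends to all such $A_0$ by $p$-complete left Kan extension, \cite[Thm.5.1]{AMMN}.

Both sides depend only on the Tate ring $A_0[\frac1p]$. Indeed, the motivic filtration on $\mathrm{TC}(-;\QQ_p)$ splits naturally, so up to a shift the left side is a natural summand of $\mathrm{HC}(A_0;\QQ_p)$, \cite[Thm.A, Cor.H]{AMMN}. An inclusion of rings of definition is an isogeny, so it induces an isogeny on each term of the cyclic bar construction, and hence an equivalence on $\mathrm{HC}(-;\QQ_p)$.

Let $L\Omega_X^{<n}$ be the sheaf associated to $A \mapsto (L\Omega^{<n}_{A_0/\ZZ})^\wedge_p[\frac1p]$. It lies in degrees $\leq n-1$. If $X$ is smooth over a finite extension $L/\QQ_p$, then it is the truncated de Rham complex $\Omega^{<n}_{X/L}$, cf.\cite[\S 7.2]{GR03}.

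Call a ring of definition \emph{small} if it has the form $\ZZ + I$ for an open ideal $I$ of topologically nilpotent elements, as $\ZZ + pA_0$ does. Small rings of definition form a filtered system, and any map of Tate rings carries each one into another.

\begin{prop} \label{prop:syn}
Let $A_0$ be a small ring of definition of a nonzero Tate $\QQ_p$-algebra. Then there is a natural equivalence
\[ \int \ZZ(n)^{\lis}(C(-,A_0),p) \simeq \ZZ_p(n)^{\syn}(A_0,p). \]
\end{prop}

\begin{proof}
Put $R = C(-,A_0)$. The stalks $R_t$ are $p$-henselian, and $R_t/p = A_0/p$ has reduction $\FF_p$. So $R_t$ and $R_t/p$ are henselian local. Let $F^n = \int \Fil^n\Kn(R,p)$. This is $(n-1)$-connective by (L2).

We first show that $\gr^n F$ is $p$-complete. By Prop.\ref{prop:congruence} we have $F^0 = \lim_j K(A_0/p^j,p)$. The homotopy groups of each term have finite $p$-power exponent, \cite[Thm.A]{GH11}, so $F^0$ is $p$-complete. For a prime $\ell \neq p$ we have $\gr^nF/\ell = 0$ by (L3). So $\ell$ is invertible on every $F^n$, and $\psi^\ell$ acts on $F^\bullet$.

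Now apply $\Phi = \mathrm{map}(\Sph[\frac1p],-)$. The filtered spectrum $\Phi F^\bullet$ is rational, its connectivity tends to infinity, and $\Phi F^0 = 0$. The operator $\psi^\ell$ acts on its graded pieces by the distinct scalars $\ell^n$, so its spectral sequence degenerates. Hence $\Phi\gr^nF = 0$, which says that $\gr^nF$ is $p$-complete.

By (L3), $\ZZ(n)^{\lis}(R_t,p)/p = \ZZ_p(n)^{\syn}(R_t,p)/p$. Since $R_t$ has $p$-completion $A_0$, the presheaf $\ZZ(n)^{\lis}(R,p)/p$ is discrete. So both sides of the asserted equivalence are the $p$-completion of $\ZZ(n)^{\lis}(A_0,p)$.
\end{proof}

For a $p$-torsion free ring $R$ put
\[ \bQ(R) = \cofib\bigl(\QQ(n)^{\lis}(R,p) \to \QQ(n)^{\lis}(R[\tfrac1p])\bigr). \]
By (L1) there is a natural cofibre sequence
\begin{equation} \label{equa:bar}
\Kn(R/p)_\QQ \to \bigoplus_n \bQ(R)[2n] \to q(R)_\QQ.
\end{equation}

\begin{theo} \label{theo:exp}
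There is a natural fibre sequence of sheaves on $X$,
\[ L\Omega^{<n}_X[-1] \to \QQ(n) \to \bQ. \]
The stalk of $\bQ$ at $x$ is $\bQ(V)$, where $V$ is the valuation ring of any dense subfield of the completion of $k(x)$.
\end{theo}

\begin{proof}
The outer terms of Eq.\eqref{equa:bar} are discrete on $R = C(-,A_0)$, by the proof of Thm.\ref{theo:K}. Hence so is $\bQ(R)$. Apply $\int$ to its defining sequence. For small $A_0$, Prop.\ref{prop:syn} and Eq.\eqref{equa:AMMN} turn the result into
\[ (L\Omega^{<n}_{A_0/\ZZ})^\wedge_p[\tfrac1p][-1] \to \widehat{\QQ(n)^{\lis}}(A) \to \bQ(A_0). \]
Taking the colimit over small $A_0$ and sheafifying gives the fibre sequence.

Next, $\bQ(A_0)$ is the same for all rings of definition, small or not. Indeed, $K_i(A_0,p^j)_\QQ$ is independent of $j$ by \cite[Thm.A]{GH11}, and the pro-group $\{K_i(A_0,p^j)\}_j$ is independent of $A_0$ by Eq.\eqref{equa:proexc}. So the stalk at $x$ is $\bQ(\OO_x^+)$.

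The maps $\OO_x^+ \to k(x)^+ \to (k(x)^+)^\wedge_p \leftarrow V$ are isomorphisms modulo $p$. By (K1) they induce equivalences on $Q$. The common value is $1$-connective by (K4), so $q = Q$ on all four rings. Now Eq.\eqref{equa:bar} gives $\bQ(\OO_x^+) \simeq \bQ(V)$.
\end{proof}

The following condition is predicted by the Beilinson--Parshin conjecture. It holds for $d \leq 1$ by theorems of Quillen and Harder, \cite{Qui72}, \cite{Har77}.
\begin{enumerate}
\item[(P$_d$)] If $E$ is a field of transcendence degree $\leq d$ over $\FF_p$, then $K_i(E)_\QQ = 0$ for $i > d$.
\end{enumerate}

\begin{coro} \label{coro:curves}
Let $X$ be smooth of dimension $d$ over a finite extension $L/\QQ_p$. Suppose that $d \leq 1$, or more generally that \textnormal{(P$_d$)} holds. Then for $n > d+1$,
\[ \QQ(n) \simeq \Omega^\bullet_{X/L}[-1], \qquad H^i(X,\QQ(n)) \cong H^{i-1}_{\mathrm{dR}}(X/L). \]
\end{coro}

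\begin{proof}
We must show that $\bQ = 0$. Since $X$ is locally \'etale over a polydisc, Krasner's lemma lets us choose $V$ so that its fraction field is finitely generated of transcendence degree $\leq d$ over $L$. The sequence of Thm.\ref{theo:exp} shows that $\bQ(V)[2n]$ is $n$-connective. So by Eq.\eqref{equa:bar} it suffices to show that $K_i(V \textrm{ on } p)$ and $K_i(V/p)$ are torsion for $i > d$.

Write $V$ as the union of its finitely generated $\OO_L$-subalgebras $B$. Choose a projective regular alteration $Y \to \Spec(B)$, \cite{dJ96}. The closure of the generic fibre in $Y \times_B V$ is projective and flat over $V$ with finite generic fibre, so it is finite free of some rank $e > 0$. By the projection formula, $e$ times the map $K_i(B \textrm{ on } p) \to K_i(V \textrm{ on } p)$ factors through $K_i(Y \textrm{ on } p) = G_i(Y/p)$. This group is torsion for $i > d$, by localisation and (P$_d$).

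Rationally, $K_i(V/p)$ is $K_i$ of the valuation ring $V/\sqrt{pV}$, whose fraction field has transcendence degree $\leq d$ over $\FF_p$. The same argument applies to this ring, over $\FF_p$ and without supports.
\end{proof}

\subsection{A perfectoid example}

\begin{prop} \label{prop:FF}
Let $C = \mathbb{C}_p^\flat$ and $n \geq 2$. Then
\[ \QQ(n)(\Spa(C,\OO_C)) \simeq (B^+_{\mathrm{crys}})^{\varphi = p^n}[-1]. \]
\end{prop}

\begin{proof}
Choose $\pi$ with $S = \OO_C/\pi \cong \OO_{\mathbb{C}_p}/p$, and let $\mathfrak{m}$ be the maximal ideal of $S$. The groups $K_*(S;\ZZ_p)$ are concentrated in even degrees, and $K_{2m}(S;\ZZ_p)$ is the torsion free group $M_m = A_{\mathrm{crys}}^{\varphi = p^m}$, \cite[Cor.8.23]{BMS19}. The spectrum $K(S,\mathfrak{m})$ is $p$-power torsion because $\mathfrak{m}$ is locally nilpotent. So its homotopy groups are $M_m \otimes \QQ_p/\ZZ_p$ in degree $2m-1$ for $m \geq 1$, and zero otherwise.

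The tower $\OO_C/\pi^{p^j}$ is isomorphic to the tower of Frobenius maps on $S$, and Frobenius acts on $M_m$ by $p^m$. Passing to the limit gives $M_m[\frac1p] = (B^+_{\mathrm{crys}})^{\varphi = p^m}$ in degree $2m-1$.

The algebraic closure of $\FF_p((\pi))$ is dense in $C$. So by (K1) and localisation, $Q(\OO_C)_\QQ$ is a filtered colimit of spectra $K(\FF_q)_\QQ[1]$, and is concentrated in degree one. Hence for $i \geq 2$ the group $\Kc_i(C)_\QQ$ is $(B^+_{\mathrm{crys}})^{\varphi = p^m}$ if $i = 2m-1$, and zero if $i$ is even.

Frobenius acts on the $K$-groups of $\FF_p$-algebras as $\psi^p$, \cite{Hil81}. So for $m \neq n$ the map $\varphi - p^m$ is invertible on $\QQ(n)^{\lis}$, and therefore on $\QQ(n)$. Thus $\Kc_{2m-1}(C)_\QQ$ lies entirely in weight $m$. Since $\QQ(n)[2n]$ is $2$-connective, the decomposition of Thm.\ref{theo:AH} gives the result.
\end{proof}

\begin{thebibliography}{EHKSY}
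\small
\bibitem[AMMN]{AMMN} B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).
\bibitem[And23]{And23} G. Andreychev, \emph{$K$-Theorie adischer R\"aume}, arXiv:2311.04394.
\bibitem[Aok24]{Aok24} K. Aoki, \emph{(Semi)topological $K$-theory via solidification}, arXiv:2409.01462.
\bibitem[Ayo15]{Ayo15} J. Ayoub, \emph{Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. 140--141 (2015).
\bibitem[Bei87]{Bei87} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987).
\bibitem[BEK14]{BEK14} S. Bloch, H. Esnault, M. Kerz, \emph{$p$-adic deformation of algebraic cycle classes}, Invent. Math. 195 (2014).
\bibitem[BEM25]{BEM25} T. Bachmann, E. Elmanto, M. Morrow, \emph{$\mathbb{A}^1$-invariant motivic cohomology of schemes}, preprint (2025).
\bibitem[BL22]{BL22} B. Bhatt, J. Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.
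\bibitem[BM23]{BM23} B. Bhatt, A. Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi 11 (2023).
\bibitem[BMS19]{BMS19} B. Bhatt, M. Morrow, P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).
\bibitem[Bou24]{Bou24} T. Bouis, \emph{Motivic cohomology of mixed characteristic schemes}, arXiv:2412.06635.
\bibitem[BS73]{BS73} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
\bibitem[CM21]{CM21} D. Clausen, A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).
\bibitem[CS19]{CS19} D. Clausen, P. Scholze, \emph{Lectures on condensed mathematics}, lecture notes (2019).
\bibitem[Dah19]{Dah19} C. Dahlhausen, \emph{Continuous $K$-theory and cohomology of rigid spaces}, arXiv:1910.10437.
\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
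\bibitem[DYZ26]{DYZ26} C. Dahlhausen, C. Yaylali, Y. Zhou, \emph{Representability of continuous $K$-theory in rigid analytic motivic $\mathbb{A}^1$-homotopy theory}, arXiv:2608.06209.
\bibitem[Efi25]{Efi25} A. Efimov, \emph{Localizing invariants of inverse limits}, arXiv:2502.04123.
\bibitem[EHKSY]{EHKSY} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020).
\bibitem[EM23]{EM23} E. Elmanto, M. Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463v1.
\bibitem[FS02]{FS02} E. Friedlander, A. Suslin, \emph{The spectral sequence relating algebraic $K$-theory to motivic cohomology}, Ann. Sci. \'ENS 35 (2002).
\bibitem[Gei04]{Gei04} T. Geisser, \emph{Motivic cohomology over Dedekind rings}, Math. Z. 248 (2004).
\bibitem[GH06]{GH06} T. Geisser, L. Hesselholt, \emph{Bi-relative algebraic $K$-theory and topological cyclic homology}, Invent. Math. 166 (2006).
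\bibitem[GH11]{GH11} T. Geisser, L. Hesselholt, \emph{On the relative and bi-relative algebraic $K$-theory of rings of finite characteristic}, J. Amer. Math. Soc. 24 (2011).
\bibitem[GR03]{GR03} O. Gabber, L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800 (2003).
\bibitem[Har77]{Har77} G. Harder, \emph{Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. 42 (1977).
\bibitem[Hil81]{Hil81} H. Hiller, \emph{$\lambda$-rings and algebraic $K$-theory}, J. Pure Appl. Algebra 20 (1981).
\bibitem[Hub96]{Hub96} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg (1996).
\bibitem[Inv26]{Inv26} \emph{On analytic $\mathbb{A}^1$-invariance of continuous $K$-theory for smooth rigid spaces}, arXiv:2612.19811.
\bibitem[Ker09]{Ker09} M. Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. 175 (2009).
\bibitem[KM21]{KM21} S. Kelly, M. Morrow, \emph{$K$-theory of valuation rings}, Compos. Math. 157 (2021).
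\bibitem[KS24]{KS24} S. Kelly, S. Saito, \emph{A procdh topology}, preprint (2024).
\bibitem[KST19]{KST19} M. Kerz, S. Saito, G. Tamme, \emph{$K$-theory of non-archimedean rings I}, Nagoya Math. J. 236 (2019).
\bibitem[Lev08]{Lev08} M. Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).
\bibitem[Mor16]{Mor16} M. Morrow, \emph{A historical overview of pro cdh descent in algebraic $K$-theory and its relation to rigid analytic varieties}, preprint (2016).
\bibitem[Mor18]{Mor18} M. Morrow, \emph{Pro unitality and pro excision in algebraic $K$-theory and cyclic homology}, J. Reine Angew. Math. 736 (2018).
\bibitem[Qui72]{Qui72} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).
\bibitem[Rio10]{Rio10} J. Riou, \emph{Algebraic $K$-theory, $\mathbb{A}^1$-homotopy and Riemann--Roch theorems}, J. Topol. 3 (2010).
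\bibitem[Sch24]{Sch24} P. Scholze, \emph{Berkovich motives}, arXiv:2412.03382.
\bibitem[Sus84]{Sus84} A. Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra 34 (1984).
\bibitem[Tam18]{Tam18} G. Tamme, \emph{Excision in algebraic $K$-theory revisited}, Compos. Math. 154 (2018).
\bibitem[vdK80]{vdK80} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. 60 (1980).
\bibitem[Wei80]{Wei80} C. Weibel, \emph{$K$-theory and analytic isomorphisms}, Invent. Math. 61 (1980).
\end{thebibliography}

\end{document}
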